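\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\bbox}{\nolinebreak\hfill$\blacksquare$\medbreak\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\res}{\mathbin{\llcorner}}
\def\<{\langle} \def\>{\rangle}

\title{Area minimizing triples of planes in $\R^6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find a nonempty open set of triples of pairwise transverse oriented
3-planes in $\R^6$ whose sum is area minimizing, although no higher multiple
of this sum is. Thus an area minimizing cone with smooth link need not have
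a calibration, and this can persist under all small motions of the planes.
The proof of minimality rests on linear equations for the symmetric functions
of the sheets of a competitor.
\end{abstract}

\section{Introduction}

This paper deals with area minimizing cones in Euclidean space and with their
multiples. A locally integral current $S$ without boundary is {\em area
minimizing} if its mass cannot be lowered by adding a compactly supported
integral cycle. The usual way to prove this is to find a {\em calibration}
\cite{HaL}: a closed form which is at most 1 on all unit simple vectors and
equals 1 on the tangent planes of $S$. The same form then calibrates
$2S,3S,\dots$, and these are minimizing too. By a theorem of H. Federer
\cite{F}, the converse holds for compact currents if flat cochains are
allowed as calibrations.

The simplest singular cones are sums of oriented planes through the origin.
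For two planes, minimality is decided by the angle criterion of D. Nance
\cite{N} and G. Lawlor \cite{L1}, and every minimizing pair is calibrated.
For 2-planes in any number, F. Morgan \cite{M1} proved that the sum is
minimizing exactly when the planes are complex lines for an orthogonal complex
structure on their span, and the K\"ahler form is then a calibration.
Minimizing hypercones \cite{F} and the oriented cones covered by Lawlor's
curvature criterion \cite{L2} also remain minimizing with any multiplicity.

For general boundaries the situation is different. L.C. Young \cite{Y},
F. Morgan \cite{M2} and B. White \cite{W} found curves in $\R^4$ whose double
bounds less than twice the least area, and Z. Liu \cite{Li} studied the
analogous phenomenon in homology classes. It is natural to ask whether this
can happen in every neighbourhood of an isolated singular point. Under a
Lagrangian constraint it does: F. Gaia, X. Li and G. Orriols \cite{GLO} proved
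that the stable cones of R. Schoen and J. Wolfson \cite{ScW} minimize among
Lagrangian disks, while their multiple covers do not. They note that they know
no area minimizing cone, in any dimension or codimension, which ceases to be
minimizing with higher multiplicity.

We show that such cones exist with smooth link, and that they fill an open set
among sums of three planes. Write the points of $\R^6$ as $(z,t,w,s)$, with
$z,w\in\C$ and $t,s\in\R$, and put
\[
P_\pm(\alpha,\sigma)=\{w=\pm z\tan\alpha,\ s=\pm t\tan\sigma\},
\qquad \Pi=\{z=0,\ t=0\}.
\]
The planes $P_\pm$ are oriented by $(z,t)$, and $\Pi$ by $(w,s)$. Our main
result (Theorem \ref{main}) is the following. {\em If $\alpha>0$ is small and
$\sigma>0$ is small enough depending on $\alpha$, then the sum $\mathcal C$ of
any three planes close enough to $P_+,P_-,\Pi$ is area minimizing, and
$k\mathcal C$ is not area minimizing for any $k\ge2$.} The link of
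$\mathcal C$ consists of three disjoint great 2-spheres of $S^5$. In
particular calibrations, which detect all minimizing pairs, miss a set of
minimizing triples of positive measure.

The multiplicity enters in the following way.
\begin{itemize}
\item For $\sigma=0$, the cone $2(P_++P_-)$ can be replaced near the origin,
at arbitrarily small cost, by the product of a complex quartic and a line.
This product meets $\Pi$ in a way which is not minimizing.
\item A competitor for $P_++P_-$ has only two sheets, which are governed by
their symmetric functions of degree at most two. These solve linear equations
whose right hand sides are controlled by the excess of mass. The resulting
estimates force the sheets to meet $\Pi$ almost orthogonally.
\end{itemize}
The use of symmetric functions is borrowed from the theory of holomorphic
chains \cite{K}.

The plan is the following. Section 2 contains what we need about pairs of
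planes. In section 3 we build a competitor for the double cone. In section 4
we blow up a hypothetical competitor for the cone itself and derive the linear
equations. In section 5 we show that the blow-up consists of three planes, and
we conclude.

\section{Pairs of planes}

\subsection{Notations and classical facts}

We write $X=(x,y)\in\R^3\times\R^3$, with $x=(z,t)$ and $y=(w,s)$. We let
$P=\{y=0\}$ and $\pi(X)=x$. An oriented plane and its current are denoted by
the same letter. For a current $S$, we denote by $\M(S)$ its mass, by $\|S\|$
its mass measure and by $\xi$ its unit tangent 3-vector. Balls $B_\rho$ are
closed, and $\varpi$ is the volume of the unit ball of $\R^3$. We use the
following facts, for which we refer to \cite{S}.

\begin{itemize}
\item[(A)] A compactly supported integral 2-cycle bounds an integral current
of least mass, which is supported in the convex hull of the cycle.
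\item[(B)] Away from its boundary a minimizing 3-current $S$ is stationary,
and $\rho^{-3}\|S\|(B_\rho(X))$ is nondecreasing. If $X\in\spt S$ and $f\ge0$
is locally convex near $\spt S\cap B_\rho(X)$, then
$f(X)\le C\rho^{-3}\int_{B_\rho(X)}f\,d\|S\|$ with an absolute constant $C$.
\item[(C)] In an open set, a sequence of minimizing cycles with locally
bounded masses has a subsequence converging to a minimizing cycle. The mass
measures converge, and the supports converge locally in Hausdorff distance.
Where the limit is a plane with multiplicity one, the convergence is smooth
(Allard's theorem).
\end{itemize}

\subsection{Two nearby planes}

Consider the real 2-forms
\[
A=\tfrac i2\,dz\wedge d\bar z,\qquad B=\tfrac i2\,dw\wedge d\bar w,\qquad
G=\mathrm{Re}\,(i\,dw\wedge d\bar z).
\]
For $0<\alpha<\pi/4$ and $0\le\sigma<\alpha$ put
$\kappa=\sin\sigma/\sin2\alpha$, $\kappa'=\kappa\cos^2\alpha/\cos\sigma$,
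$m_0=\cos2\alpha$ and
\[
\varphi_{\alpha,\sigma}=
\frac{(1-\kappa^2)(A+B)+\kappa^2m_0(A-B)}{\cos\sigma}\wedge dt
+\kappa\,G\wedge ds .
\]
For $\sigma=0$ this is $\varphi_0=(A+B)\wedge dt$. The existence of a
calibration of $P_++P_-$ is known from \cite{N}, but we need a uniform
estimate for the four forms
\[
\beta_1=dw\wedge dz\wedge dt,\quad \beta_2=dw\wedge A,\quad
\beta_3=ds\wedge dz\wedge dt,\quad \beta_4=ds\wedge A-\kappa'G\wedge dt .
\]

\begin{lemma}\label{cal}
There are absolute constants $\kappa_0,C>0$ such that, for $\kappa\le\kappa_0$,
the form $\varphi=\varphi_{\alpha,\sigma}$ calibrates $P_\pm(\alpha,\sigma)$
and every unit simple 3-vector $\xi$ satisfies
\begin{equation}\label{beta}
|\beta_i(\xi)|\le C\sqrt{1-\varphi(\xi)},\qquad i=1,\dots,4.
\end{equation}
If $\sigma>0$, then $P_\pm$ are the only planes where $\varphi=1$, and they
are nondegenerate maxima.
\end{lemma}
{\em Proof.} In the Grassmannian of oriented 3-planes, let $N$ be the set of
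planes $\ell\wedge(\cos\vartheta\,\partial_t+\sin\vartheta\,\partial_s)$,
where $\ell$ is a complex line of $\C^2$. Let $N_0\subset N$ be given by
$\vartheta=0$.

We first work on $N$, where $\beta_1,\beta_2,\beta_3$ vanish. If $\ell$ is
spanned by the unit vector $(z,w)$, put $m=|z|^2-|w|^2$ and $n+in'=2z\bar w$,
so that $m^2+n^2+n'^2=1$. Then $\varphi=f\cos\vartheta+g\sin\vartheta$, with
$f=(1-\kappa^2+\kappa^2m_0m)/\cos\sigma$ and $g=\kappa n$. Since
$\cos^2\sigma=1-\kappa^2+\kappa^2m_0^2$, Lagrange's identity gives
\begin{equation}\label{onN}
2(1-\varphi)=(\cos\vartheta-f)^2+(\sin\vartheta-g)^2+\kappa^2n'^2
+\frac{\kappa^2(1-\kappa^2)}{\cos^2\sigma}(m-m_0)^2 .
\end{equation}
This vanishes at $P_\pm$. If $\sigma>0$ these zeros are the only ones, and
they are nondegenerate because $(m,n')$ are local coordinates for $\ell$ where
$n\ne0$. Moreover
\[
\beta_4=\tfrac{1+m}2\sin\vartheta-\kappa'n\cos\vartheta
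=n\left(\kappa\tfrac{1+m}2-\kappa'f\right)+O\big(\sqrt{1-\varphi}\big).
\]
The bracket is affine in $m$, has slope $O(\kappa)$ and vanishes at $m_0$.
So (\ref{beta}) holds on $N$.

Next we check that $1-\varphi_0\ge c\dist^2(\cdot,N_0)$. Write
$\xi=e_1\wedge e_2\wedge e_3$ in an orthonormal basis with
$dt(e_1)=dt(e_2)=0\le dt(e_3)$. Then $\varphi_0(\xi)=\<Je_1,e_2\>\,dt(e_3)$,
where $J$ is multiplication by $i$ on $\C^2$, extended by zero. If
$\varphi_0(\xi)=1-d>0$, both factors are at least $1-d$. Hence
$|e_3-\partial_t|$, $|e_2-Je_1|$ and $|ds(e_1)|$ are at most $\sqrt{2d}$,
as required.

Lastly, $N$ is a component of the fixed set of the circle action
$(z,w)\mapsto e^{i\theta}(z,w)$, which preserves $\varphi$. So the gradient of
$\varphi$ is tangent to $N$ along $N$. At $N_0$ the Hessian of $\varphi_0$ is
negative definite in the directions normal to $N$, and
$\varphi=\varphi_0+O(\kappa)$. Therefore, in a fixed neighbourhood of $N_0$
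and for $\kappa$ small,
\[
1-\varphi(\xi)\ge1-\varphi(\xi')+c\dist^2(\xi,\xi'),
\]
where $\xi'$ is the point of $N$ nearest to $\xi$. Outside this neighbourhood
$1-\varphi\ge c$. All the assertions follow. \bbox

\begin{lemma}\label{pert}
Fix $\alpha$ and $\sigma>0$ with $\kappa\le\kappa_0$. For any planes
$\tilde P_\pm$ close enough to $P_\pm(\alpha,\sigma)$, there are a constant
calibration $\tilde\varphi$ of both $\tilde P_\pm$ and a linear map $L$ with
$L\tilde P_\pm=P_\pm$, such that
\begin{equation}\label{compare}
1-\varphi_{\alpha,\sigma}(L\xi/|L\xi|)\le2\,(1-\tilde\varphi(\xi)).
\end{equation}
As $\tilde P_\pm\to P_\pm$, we have $\tilde\varphi\to\varphi_{\alpha,\sigma}$
and $L\to\mathrm{Id}$.
\end{lemma}
{\em Proof.} The two planes are transverse. This gives $L$, and also
$\Lambda^3\R^6=(\Lambda^2\tilde P_+\wedge\R^6)\oplus
(\Lambda^2\tilde P_-\wedge\R^6)$. So there is exactly one 3-form
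$\tilde\varphi$ which, as a function on the Grassmannian, has a critical point
with value 1 at both $\tilde P_\pm$. It depends continuously on the planes.
By nondegeneracy, $1-\tilde\varphi\ge c\dist^2(\cdot,\{\tilde P_\pm\})$ with
$c=c(\alpha,\sigma)>0$. The functions $1-\tilde\varphi(\xi)$ and
$1-\varphi_{\alpha,\sigma}(L\xi/|L\xi|)$ vanish with their gradients at
$\tilde P_\pm$, and their difference tends to zero in $C^2$. This gives
(\ref{compare}). \bbox

\subsection{Two orthogonal planes}

Let $\mathcal J(\xi),\mathcal J'(\xi)\ge0$ be the Jacobians of the projections
of $\xi$ to $P$ and $\Pi$. In terms of principal angles,
$\mathcal J=\prod\cos\theta_i$ and $\mathcal J'=\prod\sin\theta_i$. As there
are three factors,
\begin{equation}\label{JJ}
\mathcal J+\mathcal J'\le1,\quad
\hbox{with equality only for $\pm P$ and $\pm\Pi$.}
\end{equation}

\begin{lemma}\label{inv}
Let $V_1,V_2$ be 3-planes such that the orthogonal projection of $V_2$ to
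$V_1$ has rank at most one. Let $S$ be a locally integral cycle which is
tangent almost everywhere to $V_1$ or $V_2$. Then the part $S_1$ of $S$
tangent to $V_1$ is invariant under the translations of $V_1$.
\end{lemma}
{\em Proof.} A constant 2-form $\gamma$ pulled back from $V_1$ vanishes on
$V_2$. So $S_1(d\zeta\wedge\gamma)=S(d\zeta\wedge\gamma)=0$ for all test
functions $\zeta$. This says that the derivatives of $S_1$ along $V_1$
vanish. \bbox

The next lemma adapts the vanishing calibrations of \cite{L2} to slightly
curved sheets. Let $Q=\{|x|\le1,\ |y|\le1\}$.

\begin{lemma}\label{cross}
Let $S_j$ be minimizing cycles converging to $P+\Pi$ in a neighbourhood of
$Q$. For large $j$, we have $\partial(S_j\res Q)=\Gamma_1+\Gamma_2$, where
$\Gamma_1,\Gamma_2$ are spheres close to $P\cap\partial Q$ and
$\Pi\cap\partial Q$. They bound disks $D_1,D_2$ with
$\M(D_1)+\M(D_2)\le\M(S_j\res Q)$.
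\end{lemma}
{\em Proof.} By (C), $\Gamma_1$ and $\Gamma_2$ are graphs of functions tending
smoothly to zero. The implicit function theorem gives minimal graphs $D_1,D_2$
over the unit balls with these boundaries, tending to zero in $C^4$. We extend
them to graphs $\hat D_1,\hat D_2$ over the balls of radius 2, which still
tend to zero in $C^4$. These meet at a single point $(x_0,y_0)$, which tends
to 0.

On $\hat D_1$, with coordinate $x$, let $r=|x-x_0|$. Let $\psi$ be the
primitive of the volume form given by the Poincar\'e lemma centred at $x_0$.
It is a multiple $(1+o(1))/3$ of the contraction of $\vol_P$ with $x-x_0$. On
$Q$, let $p$ be the nearest point projection to $\hat D_1$ and $d$ the
distance to $\hat D_1$. Put
\[
\tau=d/(r\circ p),\qquad \psi_1=(1-a\tau^2)_+\,p^*\psi,\qquad a=11/10 .
\]
This form is Lipschitz. Where $a\tau^2<1$,
\[
d\psi_1=\big(1-(1+o(1))\,a\tau^2/3\big)\,p^*\vol
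-\frac{2a\tau}{r\circ p}\,(\nabla d)^\flat\wedge p^*\psi ,
\]
and the two terms are orthogonal. For $X\in Q$, the point $p(X)$ lies within
$O(d)$ of $D_1$, so the mean curvature of $\hat D_1$ there is $o(1)\,d$. Hence
$|p^*\vol|\le1+o(1)\,d^2$. As $d\le2\tau$ and $a\tau^2<1$, we get
\[
|d\psi_1|^2\le(1-a\tau^2/3)^2+4a^2\tau^2/9+o(1)\tau^2
\le1-\big(a(5-4a)/9-o(1)\big)\tau^2\le1 .
\]
For large $j$, the form $\psi_1$ is supported in
$\{|y-y_0|\le0.96\,|x-x_0|\}$. Define $\psi_2$ from $\hat D_2$ in the same
way. The two supports meet only at $(x_0,y_0)$, so $|d(\psi_1+\psi_2)|\le1$
almost everywhere in the convex set $Q$. After a dilation and a mollification,
Stokes' formula gives
$\M(S_j\res Q)\ge\int_{\Gamma_1}\psi_1+\int_{\Gamma_2}\psi_2
=\M(D_1)+\M(D_2)$. \bbox

\section{The double cone}

In this section $\sigma=0$, the angle $\alpha\in(0,\pi/4)$ is fixed and
$\delta=\tan\alpha$. Constants may depend on $\delta$. The planes $P_\pm$ lie
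in $\R^5=\{s=0\}$.

\subsection{A family of quartics}

For $\lambda>0$, let $\Sigma_\lambda\subset\C^2$ be the zero set of
\[
F_\lambda(z,w)=(w^2-\delta^2z^2)^2-\lambda^3z ,
\]
and write $\varrho=|(z,w)|$. On $\Sigma_1$ we have
$z\partial_zF_1+w\partial_wF_1=3z$. The only point of $\Sigma_1$ with $z=0$ is
the origin, where $dF_1=-dz$. So $dF_1$ does not vanish on $\Sigma_1$. At
infinity on $\Sigma_1$, both $|z|$ and $|w|$ are comparable to $\varrho$, and
$|\partial_wF_1|=4|w||z|^{1/2}$. By scaling,
\begin{equation}\label{grad}
|dF_\lambda|\ge c\,\lambda^{3/2}(\lambda+\varrho)^{3/2}
\quad\hbox{on }\Sigma_\lambda .
\end{equation}

Let $\R_t$ and $\R_s$ be the $t$-axis and the $s$-axis. The tangent cone of
$\Sigma_1\times\R_t+\Pi$ at the origin is the product of the $w$-plane with
$\R_t+\R_s$. Two crossing lines can be shortened by cutting a corner. Doing
this over a large disk of the $w$-plane gains a multiple of its area and costs
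a multiple of its perimeter. So the tangent cone is not minimizing. By (C),
there is an integral cycle $Y$, supported in $B_1$, whose addition lowers the
mass of $\Sigma_1\times\R_t+\Pi$ by some $\mu>0$.

\subsection{Cutting off the quartic}

Let $n$ be a large integer. Let $g$ be the continuous radial function on
$\R^5$ which equals $1-k/n$ on the sphere $|X|=2^k$ for $0\le k\le n$, is
affine in $|X|$ on the shells between these spheres, and is locally constant
elsewhere. Put
\[
F=(w^2-\delta^2z^2)^2-g^3z .
\]
In each shell the level sets of $F$ are semialgebraic of bounded complexity.
By Crofton's formula, those of dimension 3 have volume at most $Cr^3$ in any
ball of radius $r$. So a sequence of regular level sets, with values tending
to 0, converges to a locally integral cycle $Z$ supported in $\{F=0\}$. It
equals $\Sigma_1\times\R_t$ in $B_1$ and $2(P_++P_-)$ outside $B_{2^n}$. It
has no mass on the spheres $|X|=2^k$, where the zero set has dimension 2.

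Inside the shell $2^k<|X|<2^{k+1}$ we have $dF=dF_\lambda-3g^2z\,dg$, with
$\lambda=g(X)\le1$. By (\ref{grad}), on $\{F=0\}$ the ratio of the second term
to the first is at most
\[
C|dg|\,\frac{g^{1/2}\varrho}{(g+\varrho)^{3/2}}
\le\frac{C}{n\,2^k\,(1+\varrho)^{1/2}} .
\]
So $Z$ is smooth there with multiplicity one. Its tangent plane is within this
distance of the kernel of $dF_\lambda$, where $\varphi_0$ attains its maximum.
Hence $1-\varphi_0(\xi)\le Cn^{-2}4^{-k}(1+\varrho)^{-1}$.

For $0\le i\le k+1$, the part of the shell where $\varrho\le2^i$ is covered by
$C2^{k-i}$ balls of radius $2^i$. So $Z$ has mass at most $C2^k4^i$ there.
Summing over $i$, the integral of $1-\varphi_0$ over the shell is at most
$Cn^{-2}$. There are $n$ shells, and $Z-2(P_++P_-)$ is a compactly supported
cycle. Therefore
\[
\|Z\|(B_{2^n})-\|2(P_++P_-)\|(B_{2^n})=\int(1-\varphi_0)\,d\|Z\|\le C/n .
\]
This leads to the following result.

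\begin{theorem}\label{double}
For any planes $\tilde P_\pm,\tilde\Pi$ close enough to $P_\pm(\alpha,0),\Pi$
and any $k\ge2$, the current $k(\tilde P_++\tilde P_-+\tilde\Pi)$ is not area
minimizing.
\end{theorem}
{\em Proof.} Choose $n$ with $C/n<\mu$. Then $Z+\Pi+Y$ has less mass in
$B_{2^n}$ than $2P_++2P_-+\Pi$, and agrees with it outside. If the planes are
moved slightly, the old and new boundaries on $\partial B_{2^n}$ are joined by
a current of small mass. So $2\tilde P_++2\tilde P_-+\tilde\Pi$ is not
minimizing either. Adding more copies of the planes preserves this, since their
masses add. \bbox

\section{Blow-up and linear equations}

We turn to multiplicity one. Throughout sections 4 and 5 we make the following
assumption, in order to reach a contradiction.

\begin{itemize}
\item[(H)] There are $\alpha_j,\sigma_j>0$, with $\alpha_j\to0$ and
$\sigma_j/\alpha_j\to0$, such that each triple
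$(P_\pm(\alpha_j,\sigma_j),\Pi)$ is a limit of triples whose sum is not
minimizing.
\end{itemize}
We choose such a sum $\mathcal C_j=P_+^j+P_-^j+\Pi^j$ so close to the model
that $\Pi^j\to\Pi$ and that Lemma \ref{pert} applies, with calibrations
$\varphi_j\to\varphi_0$ and maps $L_j\to\mathrm{Id}$. Let $T_j$ have least mass
among integral currents with boundary $\partial(\mathcal C_j\res B_1)$. Then
\begin{equation}\label{less}
\M(T_j)<3\varpi .
\end{equation}
Note that a current with the boundary of $(P^j_++P^j_-)\res B_1$ has mass at
least $2\varpi$, and that a current with the boundary of $\Pi^j\res B_1$ has
mass at least $\varpi$. So it suffices to split $T_j$ into two such currents
without adding mass. We pass freely to subsequences.

\subsection{The scale at which the sheets are joined}

Fix a small absolute constant $\eta\in(0,1/4)$, to be specified in Lemma
\ref{height}. Consider the open cones
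\[
U=\{|y|<\eta|x|\},\qquad U'=\{|x|<\eta|y|\}.
\]
If $\spt T_j\subset U\cup U'\cup\{0\}$, then $T_j\res U$ and $T_j\res U'$ give
the splitting, because a flat 2-chain supported at a point is zero. Hence
\[
r_j=\max\{|X|:\ X\in\spt T_j\setminus(U\cup U')\}>0 .
\]

We claim that $r_j\to0$. A limit $T$ of the $T_j$ has mass at most $3\varpi$
and has the boundary of $(2P+\Pi)\res B_1$. Its projections to $P$ and $\Pi$
have masses $2\varpi$ and $\varpi$. By (\ref{JJ}), it is tangent almost
everywhere to $P$ or $\Pi$. Lemma \ref{inv} shows that the compactly supported
cycle $T-(2P+\Pi)\res B_1$ vanishes. So $\spt T_j$ approaches $P\cup\Pi$
inside $B_1$ by (C). It also does so near $\partial B_1$ by (A), since the
points of the convex hull which are close to the unit sphere are close to
$\spt\partial T_j$. This proves the claim.

Extend $T_j$ by $\mathcal C_j$ outside $B_1$ and dilate by $1/r_j$. We obtain
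cycles $S_j$, with $\|S_j\|(B_\rho)\le3\varpi\rho^3$ for all $\rho$ by (B).
They converge to a minimizing cycle $S$ in $\R^6$, and (B) gives
$\|S\|(B_\rho(X))\le3\varpi\rho^3$ for all balls. Outside $B_1$, the support
of $S$ lies in $\overline U\cup\overline{U'}$. Moreover
\begin{equation}\label{point}
\spt S\hbox{ contains a unit vector which is not in }U\cup U'.
\end{equation}
The two {\em ends} of $S$ are
\[
E=S\res(\overline U\cap\{|x|>1\}),\qquad
E'=S\res(\overline{U'}\cap\{|y|>1\}).
\]
By the constancy theorem applied to $S_j$, the end $E$ projects to $P$ with
degree 2, and $E'$ projects to $\Pi$ with degree 1.

Let $\chi_0$ be a smooth cut-off, equal to 0 near $B_1$ and to 1 outside $B_2$.
The current $(S_j-\mathcal C_j)\res U$ has compact support and no boundary
outside $B_1$. Applying its boundary to $\chi_0$ times a linear primitive of
$\varphi_j$, we see that its value on $\chi_0\varphi_j$ is bounded. The same
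holds in $U'$ with $\vol_{\Pi^j}$. These forms calibrate $\mathcal C_j$, so
(\ref{less}) gives
\begin{equation}\label{deficit}
\int_U(1-\varphi_j(\xi))\,d\|S_j\|
+\int_{U'}(1-\vol_{\Pi^j}(\xi))\,d\|S_j\|\le C .
\end{equation}
By (C), the function $e=\sqrt{1-\varphi_0(\xi)}$ is therefore in $L^2(\|E\|)$,
and $\sqrt{1-\vol_\Pi(\xi)}$ is in $L^2(\|E'\|)$.

\subsection{Equations for the traces}

For a continuous function $f(y)$, define the locally integrable function
$\Tr f$ on $\{|x|>1\}$ by $\int\zeta\,\Tr f\,dx=E(\zeta f\,\vol_P)$. By the
area formula, for almost every $x$ the value $\Tr f(x)$ is a finite sum
$\sum\theta_if(y_i)$ over the fibre above $x$. The $\theta_i$ are nonzero
integers with sum 2. We use
\[
p_1=\Tr w,\qquad p_2=\Tr w^2,\qquad q_1=\Tr s,\qquad q_2=\Tr|s| .
\]
Let $\chi(x)$ be a smooth cut-off, equal to 0 for $|x|\le2$ and to 1 for
$|x|\ge3$. Let $K$ be the gradient of the fundamental solution of the
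Laplacian in $\R^3$, so that $|K(x)|\le C|x|^{-2}$. Put
\[
A_k=\{2^k\le|x|<2^{k+1}\},\qquad A_k^*=A_{k-1}\cup A_k\cup A_{k+1},
\]
and let $\<F\>_k$ be the mean of $|F|$ on $A_k$. For a vector measure $\nu$
supported in $\{|x|\ge2\}$,
\begin{equation}\label{kernel}
\<K*\nu\>_k\le C\sum_{l\ge1}4^{-\max(k,l)}\,|\nu|(A_l).
\end{equation}

\begin{lemma}\label{traces}
There are a real number $b$ and locally finite vector measures
$\nu_1,\dots,\nu_4$, supported in $\{|x|\ge2\}$, such that
\[
\chi p_1=K*\nu_1,\qquad \chi q_1=K*\nu_3,\qquad \chi q_2=2b+K*\nu_4,
\]
\begin{equation}\label{p2}
(\chi p_2)(x)=\int\big(K(x-x')-K(-x')\big)\cdot d\nu_2(x').
\end{equation}
On $\{|x|>3\}$ we have $|\nu_i|\le C\pi_*(e\,\|E\|)$ for $i\ne2$, and
$|\nu_2|\le C\pi_*(|w|\,e\,\|E\|)$.
\end{lemma}
{\em Proof.} Let $E_j$ be the part of $(L_j)_\#(S_j\res U)$ above
$\{|x|>3/2\}$. It has no boundary there and converges to $E$. It lies in
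$\{|y|\le|x|\}$, has mass at most $C8^l$ above $A_l$, and equals
$(P_++P_-)(\alpha_j,\sigma_j)$ near infinity. By (\ref{compare}) and
(\ref{deficit}), $e_j=\sqrt{1-\varphi_{\alpha_j,\sigma_j}(\xi)}$ is bounded in
$L^2(\|E_j\|)$. With traces taken on $E_j$, the functions
\[
p_1^j=\Tr w,\qquad p_2^j=\Tr w^2-2z^2\tan^2\alpha_j,\qquad q_1^j=\Tr s
\]
vanish near infinity. They converge to $p_1,p_2,q_1$ as distributions.

If $\gamma$ is a constant 2-form on $P$ and $f$ is smooth, the relation
$E_j(d(\zeta f\gamma))=0$ says that $d(\Tr f)\wedge\gamma$ is the image under
$\pi$ of the measure $(df\wedge\gamma)(\xi)\,\|E_j\|$. So (\ref{beta}) shows
that
\[
\partial_{\bar z}p_1^j,\qquad \partial_tp_1^j,\qquad\partial_{\bar z}q_1^j,
\qquad \partial_tq_1^j-2\kappa_j'\,\mathrm{Re}\,\partial_zp_1^j
\]
are measures bounded by $C\pi_*(e_j\|E_j\|)$. Likewise
$\partial_{\bar z}p_2^j$ and $\partial_tp_2^j$ are bounded by
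$C\pi_*(|w|e_j\|E_j\|)$. We now apply the identities
\begin{align*}
\Delta p&=4\partial_z(\partial_{\bar z}p)+\partial_t(\partial_tp),\\
\Delta q&=4\partial_z(\partial_{\bar z}q)
+\partial_t(\partial_tq-2\kappa_j'\,\mathrm{Re}\,\partial_zp)
+2\kappa_j'\,\mathrm{Re}\,\partial_z(\partial_tp),
\end{align*}
the first to $\chi p_1^j$ and $\chi p_2^j$, and the second to
$(p,q)=(\chi p_1^j,\chi q_1^j)$. The Laplacian of each of these three
functions is thus the divergence of a measure $\nu^j$. This measure satisfies
the above bounds on $\{|x|>3\}$, and has bounded mass on $\{|x|\le4\}$. The
function has compact support, so it equals $K*\nu^j$. Since $\chi p_2^j$
vanishes near 0, we may subtract the value at 0, which gives the form
(\ref{p2}).

By the Cauchy--Schwarz inequality, $|\nu^j|(A_l)\le C2^{3l/2}$ for $p_1^j$ and
$q_1^j$, and $|\nu^j|(A_l)\le C2^{5l/2}$ for $p_2^j$. For bounded $x$ and
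$x'\in A_l$ with $l$ large, the corresponding kernels are $O(4^{-l})$ and
$O(8^{-l})$. So the tails of the integrals are uniformly small, and the
formulas pass to the limit. The limit measures are given by the same
derivatives of $\chi p_1,\chi p_2,\chi q_1$, with $\kappa'=0$. Their bounds
follow from (\ref{beta}) for $\varphi_0$.

For $q_2$, approximate $|s|$ by smooth 1-Lipschitz functions and use
$\beta_3$ and $\beta_4$ with $\kappa'=0$. This gives the bound for
$\nu_4=\nabla(\chi q_2)$. By Poincar\'e's inequality the mean oscillation of
$q_2$ on $A_k^*$ is $O(2^{-k/2})$, so $\<q_2\>_k$ is bounded. By
(\ref{kernel}), the harmonic function $\chi q_2-K*\nu_4$ then has bounded
means $\<\cdot\>_k$. It is therefore constant. \bbox

Let $a_l$ be the norm of $e$ in $L^2(\|E\|)$ above $A_l$, and let $h_l$ be the
supremum of $|w|$ on $\spt E$ above $A_l$. Then $a_l\to0$, and for $l\ge2$
\begin{equation}\label{nu}
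|\nu_i|(A_l)\le C2^{3l/2}a_l\quad(i\ne2),\qquad
|\nu_2|(A_l)\le C2^{3l/2}a_lh_l .
\end{equation}
From (\ref{kernel}) we deduce
\begin{equation}\label{linear}
\<p_1\>_k+\<q_1\>_k+\<q_2-2b\>_k=o(2^{-k/2}).
\end{equation}
The end $E'$ is simpler. Each form $dx_i\wedge dy_k\wedge dy_l$ is bounded by
$C\sqrt{1-\vol_\Pi(\xi)}$. After a rotation taking $\Pi^j$ to $\Pi$, the trace
of $|x|$ vanishes near infinity. So the same proof, with $x$ and $y$
exchanged, gives
\begin{equation}\label{linear'}
\<\Tr_{E'}|x|\>_k=o(2^{-k/2}).
\end{equation}

\section{The blow-up is a sum of planes}

\subsection{From traces to heights}

We call the fibre of $E$ above $x$ {\em good} if all its $\theta_i$ are
positive. It then consists of two points, counted with multiplicity. This is
where the integer multiplicities and the degree 2 are used.

\begin{lemma}\label{height}
Let $\eta$ be small enough. Let $f(y)\ge0$ be Lipschitz, and locally convex
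near $\spt E$ for large $|x|$. Assume that $f\le\Phi(x)$ on almost every good
fibre, with $\Phi$ locally integrable. Then the supremum $f_k$ of $f$ on
$\spt E$ above $A_k$ satisfies
\[
f_k\le C8^{-k}+C\sum_{l\ge2}8^{-|k-l|}\<\Phi\>_l .
\]
The same holds for $E'$, whose good fibres consist of one point.
\end{lemma}
{\em Proof.} The parts of $E$ and $E'$ above $\{|x|\le\rho\}$ and
$\{|y|\le\rho\}$ lie in the ball of radius $\rho\sqrt{1+\eta^2}$. Their masses
are at least $2\varpi(\rho^3-1)$ and $\varpi(\rho^3-1)$. Comparing with the
mass bound for $S$, we find for large $k$
\[
\|E\|(\pi^{-1}A_k^*)\le2|A_k^*|+C\eta^28^k .
\]
Here and in the next two displays $C$ is absolute. A fibre which is not good
has $\sum|\theta_i|\ge4$. So these fibres lie above a subset of $A_k^*$ of
measure at most $C\eta^28^k$. Put
$\lambda_k=\eta^{-2}\sum_{|l-k|\le1}\<\Phi\>_l$. The set where $\Phi>\lambda_k$
also has measure at most $C\eta^28^k$ in $A_k^*$. Above each remaining point
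there are two points where $f\le\lambda_k$. Hence
\[
\|E\|\big(\{f>\lambda_k\}\cap\pi^{-1}A_k^*\big)\le C\eta^28^k .
\]
A ball of radius $2^{k-2}$ centred on $\spt E$ above $A_k$ lies above $A_k^*$
and misses $\overline{U'}$. Applying (B) to $(f-\lambda_k)_+$ in this ball, we
get
\[
f_k\le\lambda_k+C\eta^2\max(f_{k-1},f_k,f_{k+1})
\]
for all $k$ larger than some $k_0$. We fix $\eta$ so that $C\eta^2\le1/8$, and
iterate this inequality. Either the index reaches $k_0$, which leaves a term
$O(8^{-k})$, or the remainder tends to zero, because $f_l=O(2^l)$. The proof
for $E'$ is the same. \bbox

\subsection{Decay of the ends}

\begin{proposition}\label{decay}
There are a finite set $V\subset\R^3$ and $v_0\in\R^3$ with the following
properties.
\begin{itemize}
\item[a)] At infinity, $\dist(y,V)=o(|x|^{-1/2})$ on $\spt E$, and
$|x|=o(|y|^{-1/2})$ on $\spt E'$.
\item[b)] For large $|x|$, let $E_v$ be the part of $E$ near the plane
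$P+v=\{y=v\}$, and let $m_v$ be its degree. Then
$\sum_{v\in V}m_v(P+v)=(P+v_0)+(P-v_0)$.
\end{itemize}
\end{proposition}
{\em Proof.} The assertion on $E'$ follows from (\ref{linear'}) and Lemma
\ref{height}.

\paragraph{Step 1: the heights are bounded.}
On a good fibre $w=\frac12p_1\pm\sqrt{\frac12p_2-\frac14p_1^2}$. So $w$ lies
within $|p_1|$ of a square root of $p_2/2$, and
\begin{equation}\label{wbound}
|w|\le|p_1|+|p_2|^{1/2}.
\end{equation}
Since $h_l\le C2^l$, formulas (\ref{p2}) and (\ref{nu}) give
\[
\<p_2\>_k\le C\sum_{l\le k+1}4^{-l}2^{5l/2}+C\sum_{l>k+1}2^k8^{-l}2^{5l/2}
\le C2^{k/2}.
\]
By Lemma \ref{height}, $h_k\le C2^{k/4}$. Now $\sum4^{-l}|\nu_2|(A_l)$
converges, so (\ref{p2}) becomes
\[
\chi p_2=2c^2+K*\nu_2
\]
for some $c\in\C$. By (\ref{kernel}), $\<p_2\>_k$ is bounded, and so is $h_k$
by Lemma \ref{height} again. On a good fibre we also have $|s|\le q_2$. So $s$
is bounded on $\spt E$, and $b\ge0$ by (\ref{linear}). We set
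$V=\{\pm c\}\times\{\pm b\}$.

\paragraph{Step 2: the heights tend to $V$.}
Let $x_n\to\infty$. The heights are bounded, so $E$ has mass at most $C\rho^3$
above any ball of radius $\rho\ge1$. Hence, for $1\le\rho\le|x_n|/2$ and all
$i$, we have $|\nu_i|(B_\rho(x_n))\le\varepsilon_n\rho^{3/2}$ with
$\varepsilon_n\to0$. We sum over dyadic $\rho$, and use (\ref{nu}) outside
$B_{|x_n|/2}(x_n)$. This shows that $(K*\nu_i)(x_n+\cdot)\to0$ locally in
$L^1$.

A subsequence of the translates of $E$ by $-x_n$ converges to a minimizing
cycle $E_\infty$, with bounded heights and degree 2. It is calibrated by
$\varphi_0$, since $e\in L^2(\|E\|)$. Its traces are $p_1=q_1=0$, $p_2=2c^2$
and $q_2=2b$. Its tangent planes are of the form $\ell\wedge\partial_t$, with
$\ell$ a complex line, and $\vol_P\ge0$ on them. So almost every fibre is good,
and consists of two opposite points of $V$.

The part of $E_\infty$ where $\vol_P>0$ thus lies in the planes $P+v$. The
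rest is tangent to the $(w,t)$-space. By Lemma \ref{inv} it is invariant under
translations in $w$, so it vanishes, the heights being bounded. By the
constancy theorem, $E_\infty=(P+v_0)+(P-v_0)$ for some $v_0\in V$. The
supports converge and the sequence $x_n$ was arbitrary, so $\dist(y,V)\to0$ at
infinity on $\spt E$. The degrees $m_v$ are constant and can be read on
$E_\infty$. This proves b).

\paragraph{Step 3: the rate.}
The functions $\dist(s,\{\pm b\})$ and $\dist(w,\{\pm c\})$ are now locally
convex near $\spt E$ for large $|x|$. On a good fibre,
\[
\dist(s,\{\pm b\})\le|q_1|+|q_2-2b|,\qquad
\dist(w,\{\pm c\})\le|p_1|+\frac{|p_2-2c^2|}{2|c|},
\]
the second inequality assuming $c\ne0$. As $h_l$ is bounded,
$\<p_2-2c^2\>_k=o(2^{-k/2})$. So Lemma \ref{height} and (\ref{linear}) give
a), except for the coordinate $w$ when $c=0$.

In that case put $u_k=2^kh_k^2$. By (\ref{kernel}) and (\ref{nu}),
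\[
2^k\<p_2\>_k\le C2^{-k}+C\sum_{l\ge2}2^{-|k-l|}a_l\sqrt{u_l}.
\]
Lemma \ref{height}, applied with (\ref{wbound}), and the Cauchy--Schwarz
inequality then give
\begin{equation}\label{uk}
u_k\le o(1)+C\sum_{l\ge2}2^{-|k-l|}a_l\sqrt{u_l}.
\end{equation}
For $0<\gamma\le1$ let $N_\gamma=\sup_k2^{-\gamma k}u_k$. Then $N_1<\infty$,
and (\ref{uk}) gives $N_\gamma\le N_{\gamma/2}\le C+C\sqrt{N_\gamma}$, with
$C$ independent of $\gamma$. So the $N_\gamma$ are all finite, and they are
uniformly bounded. Hence $u_k$ is bounded. Since $a_l\to0$, (\ref{uk}) shows
that $u_k\to0$. \bbox

\subsection{Conclusion}

\begin{proposition}\label{planes}
We have $S=(P+v_0)+(P-v_0)+\Pi$.
\end{proposition}
{\em Proof.} Let $d_k=o(2^{-k/2})$ bound the distances in Proposition
\ref{decay} a) above the annuli $A_k^*$, for both ends. Let $\zeta(x)$ be a
standard cut-off, supported in $A_k^*$ and equal to 1 on $A_k$. Stationarity
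of $E_v$ for the vector field $\zeta^2\,(0,y-v)$ gives
\begin{equation}\label{cacc}
\int_{\pi^{-1}A_k}|\nabla^Sy|^2\,d\|E_v\|\le C2^kd_k^2=o(1).
\end{equation}
Choose $R\in[2^k,\frac32\,2^k]$ such that the slices of both ends at radius
$R$ are integral, and put
\[
S_R=S-E\res\{|x|>R\}-E'\res\{|y|>R\}.
\]
Let $\vartheta(x)$ be a cut-off equal to 0 for $|x|\le R$ and to 1 for
$|x|\ge2^{k+1}$, with $|\nabla\vartheta|\le C2^{-k}$. We push
$E_v\res\{|x|>R\}$ forward by $(x,y)\mapsto(x,v+\vartheta(x)(y-v))$. By the
inequality between arithmetic and geometric means, the tangential Jacobian of
this map above $A_k$ is at most $1+C(|\nabla^Sy|^2+4^{-k}d_k^2)$. By
(\ref{cacc}), the mass increases by at most $o(1)$. We do the same with $E'$,
and fill in with flat disks of radius $R$. Their multiplicities are $m_v\ge0$
and 1, with sum 3. Since $S$ is minimizing,
\[
\M(S_R)\le3\varpi R^3+o(1).
\]

On the other hand, the projection of $\partial S_R$ to $P$ is twice the sphere
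of radius $R$, plus a cycle supported in a ball of radius $d_k$. Its
projection to $\Pi$ is the sphere of radius $R$, plus cycles supported in at
most four balls of radius $d_k$. By the constancy theorem,
\[
\int(\mathcal J+\mathcal J')\,d\|S_R\|\ge3\varpi R^3-o(1).
\]
Letting $k\to\infty$ and using (\ref{JJ}), we see that $S$ is tangent almost
everywhere to $P$ or $\Pi$. By Lemma \ref{inv}, its support is a union of
translates of these two planes. Proposition \ref{decay} identifies the
translates and their multiplicities. \bbox

\begin{theorem}\label{single}
There is $\varepsilon>0$ with the following property. If
$0<\alpha<\varepsilon$ and $0<\sigma<\varepsilon\alpha$, then the sum of any
three planes close enough to $P_+(\alpha,\sigma)$, $P_-(\alpha,\sigma)$, $\Pi$
is area minimizing.
\end{theorem}
{\em Proof.} Otherwise (H) holds, and Proposition \ref{planes} applies. By
(\ref{point}), $v_0\ne0$. So $S$ consists of three planes with multiplicity
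one, which cross orthogonally at the two points $(0,\pm v_0)$.

Take small disjoint homothetic copies $Q_\pm$ of $Q$ centred at these points.
Take $R>2$ so large that $Q_\pm\subset B_{R/2}$ and that the planes $P\pm v_0$
lie in $U$ outside $B_{R/2}$. In $B_R\setminus(Q_+\cup Q_-)$, for large $j$,
the current $S_j$ is the sum of two parts with disjoint supports, one near the
planes $P\pm v_0$ and one near $\Pi$. Outside $B_{R/2}$ it is the sum of its
parts in $U$ and $U'$. The two decompositions agree on the overlap. Inside
$Q_\pm$ we replace $S_j$ by the disks of Lemma \ref{cross}, which does not
increase the mass.

After scaling back, we obtain two currents with the boundaries of
$(P_+^j+P_-^j)\res B_1$ and $\Pi^j\res B_1$, whose total mass is at most
$\M(T_j)$. Hence $\M(T_j)\ge3\varpi$, which contradicts (\ref{less}). \bbox

We can now state the main result.

\begin{theorem}\label{main}
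There is a nonempty open set of triples of pairwise transverse oriented
3-planes in $\R^6$ whose sum $\mathcal C$ is area minimizing, while
$k\mathcal C$ is not area minimizing for any $k\ge2$. Such a cone has smooth
link, and it has no calibration in any neighbourhood of its vertex.
\end{theorem}
{\em Proof.} Fix $0<\alpha<\min(\varepsilon,\pi/4)$. Choose
$0<\sigma<\varepsilon\alpha$ so small that the triple
$(P_\pm(\alpha,\sigma),\Pi)$ is interior to the set given by Theorem
\ref{double}. These three planes are pairwise transverse, and Theorems
\ref{double} and \ref{single} apply to all nearby triples. A calibration near
the vertex, even by a flat cochain, would make $2\mathcal C$ minimizing in a
small ball, and hence everywhere by scaling. \bbox

\begin{remark}\em
The dimension 3 cannot be lowered, by \cite{M1}, and $\R^6$ is the smallest
space containing two 3-planes which meet only at the origin. Our links are
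disconnected, and the construction does not decide whether there is an example
with connected smooth link.
\end{remark}

\end{document}
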